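\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\swapnumbers
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\M}{\mathbb{M}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\del}{\partial}
\newcommand{\la}{\lambda}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}

\title[Willmore energy perpendicular to the sphere]{The Willmore energy of submanifolds perpendicular to the sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider compact immersed submanifolds $M$ of dimension $n\geq3$ and arbitrary codimension which meet the unit sphere perpendicularly. For every area up to that of the flat disk, we prove that spherical caps are the only minimizers of $\int_M|H|^2+\frac{2n}{n-1}|\del M|$. The inequality which Lambert and Scheuer obtained for convex disks from the inverse mean curvature flow follows for all such $M$, with the optimal coefficient. The minimizing property holds for every umbilic support in every space form. It comes from a complete family of sharp Sobolev trace inequalities on $M$.
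\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $M$ be a smooth, compact and connected manifold of dimension $n\geq 3$ with nonempty boundary. We study smooth immersions $X\colon M\to\R^{n+d}$, $d\geq1$, which are perpendicular to the unit sphere from the inside. With $\eta$ denoting the outward unit conormal, this means
\begin{equation}\label{Perp}
|X|=1,\qquad \eta=X\qquad\text{on }\del M.
\end{equation}
There is no assumption on the curvature or the topology of $M$, and $X(M)$ may leave the ball. Let $H$ be the mean curvature vector, so that $|H|=n$ for a unit $n$-sphere, and let $\omega_n$ be the volume of the unit $n$-disk. A \emph{cap} is a totally umbilic embedded disk satisfying the boundary condition. Caps exist for every area in $(0,\omega_n]$, the largest ones being the flat unit disks. Our first result is the following.

\begin{thm}\label{Main}
Let $X$ satisfy \eqref{Perp}.
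\begin{enumerate}[(i)]
\item If $|M|\leq\omega_n$ and $C$ is a cap with $|C|=|M|$, then
\begin{equation}\label{Main1}
\int_M|H|^2+\frac{2n}{n-1}|\del M|\geq\int_C|H|^2+\frac{2n}{n-1}|\del C|,
\end{equation}
with equality if and only if $M$ is a cap.
\item Without restriction on the area,
\begin{equation}\label{Main2}
\frac{n-1}{2n}\,|M|^{\frac{2-n}{n}}\int_M|H|^2+\omega_n^{\frac{2-n}{n}}|\del M|\geq\omega_n^{\frac{2-n}{n}}|\Sp^{n-1}|,
\end{equation}
with equality if and only if $M$ is a flat unit disk. The coefficient $\frac{n-1}{2n}$ cannot be lowered.
\end{enumerate}
\end{thm}

The problem comes from the inverse mean curvature flow. Lambert and Scheuer \cite{LS1} showed that this flow takes a strictly convex disk satisfying \eqref{Perp}, with $d=1$, to a flat disk. In \cite{LS2} they used the convergence to prove \eqref{Main2} for embedded convex disks of codimension one, with $\frac12$ in place of $\frac{n-1}{2n}$. Their model was the inequality
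\[
\frac14\int_M|H|^2+|\del M|\geq2\pi
\]
of Volkmann \cite{Vol}, which is valid for all surfaces in any codimension. For $n\geq3$ the subsequent work that we know of retains a convexity assumption, cf.~\cite{SWX,CHL,PS}. Both parts of Theorem~\ref{Main} turn into Volkmann's inequality if one puts $n=2$, and they extend it to all dimensions with no added hypothesis. If $H=0$, then $|\del M|=n|M|$, and \eqref{Main2} is the area bound of Brendle \cite{Br1}, proved for surfaces by Fraser and Schoen \cite{FS}.

It is asked in \cite{LS1} how the flow behaves for different supporting hypersurfaces. For the inequality we can treat all umbilic ones. Let $\M$ be the simply connected space form of dimension $n+d$ and curvature $K$. Let $S\subset\M$ be a complete, connected, totally umbilic hypersurface with unit normal $\nu$ and principal curvature $k\in\R$, i.e. $D_T\nu=kT$ for $T$ tangent to $S$. The boundary condition now reads
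\begin{equation}\label{PerpS}
X(\del M)\subset S,\qquad \eta=\nu\circ X\quad\text{on }\del M.
\end{equation}
This includes both sides of geodesic spheres, horospheres, equidistant hypersurfaces and hyperplanes.

Given $\tau\in\R$ and $v>0$, there is exactly one $\la\in\R$ such that the $n$-dimensional space form of curvature $\la$ contains a geodesic ball $B$ of volume $v$ whose boundary has principal curvatures $\tau$, see Section~\ref{Notation}. We put
\begin{equation}\label{Itau}
I_\tau(v)=n^2\la|B|+\frac{2n}{n-1}\,\tau\,|\del B|.
\end{equation}

\begin{thm}\label{SpaceForms}
Every immersion $X\colon M\to\M$ with \eqref{PerpS} satisfies
\[
\int_M\bigl(|H|^2+n^2K\bigr)+\frac{2n}{n-1}\,k\,|\del M|\geq I_k(|M|).
\]
Equality holds if and only if $M$ is a cap.
\end{thm}

Both theorems are obtained by inserting constants into a functional inequality. Let $2^*=\frac{2n}{n-2}$, $2^\#=\frac{2(n-1)}{n-2}$ and
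\[
\Q(f)=\int_M\Bigl(\frac{4n}{n-2}|\nabla f|^2+\bigl(|H|^2+n^2K\bigr)f^2\Bigr)+2nk\int_{\del M}f^2 .
\]

\begin{thm}\label{Sobolev}
If \eqref{PerpS} holds, then for all $\tau\in\R$ and $f\in H^1(M)$
\begin{equation}\label{Sobolev1}
\Q(f)-\frac{2n(n-2)}{n-1}\,\tau\int_{\del M}|f|^{2^\#}\geq I_\tau\Bigl(\int_M|f|^{2^*}\Bigr),
\end{equation}
where $I_\tau(0)=0$.
\end{thm}

When $M$ is a flat disk, \eqref{Sobolev1} is a form of the sharp Sobolev trace inequalities of Escobar \cite{Esc} and Carlen and Loss \cite{CL}, see also \cite{MN}. Thus this whole family holds on every free boundary submanifold, with unchanged constants.

The method also applies to supports which are not umbilic. For an immersion into $\R^{n+d}$ write
\[
\Q_0(f)=\int_M\Bigl(\frac{4n}{n-2}|\nabla f|^2+|H|^2f^2\Bigr).
\]

\begin{thm}\label{Other}
Let $X\colon M\to\R^{n+d}$ be an immersion and $f\in H^1(M)$.
\begin{enumerate}[(i)]
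\item Let $\Omega$ be a smooth convex domain with $X(\del M)\subset\del\Omega$. Suppose either that $\eta$ is the inward normal of $\Omega$ and $\theta=\frac12$, or that $\eta$ is the outward normal and $\Omega$ contains a translate of an open cone which covers the fraction $\theta$ of the unit sphere. Then
\[
\Q_0(f)\geq n^2\bigl(\theta|\Sp^n|\bigr)^{\frac2n}\Bigl(\int_M|f|^{2^*}\Bigr)^{\frac{n-2}{n}}.
\]
\item Let $d\leq2$ and impose no boundary condition. Then for all $R>0$
\[
\Q_0(f)+\frac{2n(n-2)}{n-1}\,R\int_{\del M}|f|^{2^\#}\geq J_R\Bigl(\int_M|f|^{2^*}\Bigr),
\]
where $J_R(v)$ is the minimum of the left hand side on a flat $n$-disk, subject to $\int|f|^{2^*}=v$.
\end{enumerate}
\end{thm}

The closest earlier result on the analytic side is the sharp $L^2$-Michael--Simon inequality of Case and Mengesha \cite{CM}, proved by conformal invariance and an argument of Frank and Lieb; for minimal immersions see also \cite{XZ}. The case $\tau=0$ of Theorem~\ref{Sobolev} is essentially their inequality on the double of $M$. For constant $f$ that case is strict on every cap in the unit ball, so it does not give Theorem~\ref{Main}. Our proof does not use \cite{CM}.

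We work with the Alexandrov--Bakelman--Pucci method on the normal bundle, which is due to Brendle \cite{Br2} and builds on work of Cabr\'e \cite{Cab}. The choice of a Sobolev extremal as the target density goes back to Cordero-Erausquin, Nazaret and Villani \cite{CNV}. Its restrictions to half-spaces and balls appear in the flat setting in \cite{Naz,MN} and \cite{MV}. For the covering arguments behind Theorem~\ref{Other}(i) compare \cite{CGR,LWW} and \cite{CRS}.

\begin{rem}
Theorem~\ref{Other} does not identify the minimizers of the Willmore energy for a general support. We also do not prove a sharp inequality for $\int|H|$. For closed mean convex hypersurfaces that problem has just been solved in $\R^3$, cf.~\cite{FM,LL}, and it remains open in higher dimensions.
\end{rem}

The paper is organized as follows. In Section~\ref{Notation} we move $S$ to a hyperplane and describe the model balls. Section~\ref{Normal} contains the key estimate, an integral bound on each normal space which loses nothing in high codimension. In Section~\ref{Volume} we deduce lower volume bounds for certain conformal metrics on $M$. A minimization argument converts these into Sobolev inequalities in Section~\ref{SobolevSec}. The geometric inequalities and their equality cases follow in Section~\ref{Caps}.

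\section{Setting and notation}\label{Notation}

The induced metric is $g$, its connection is $\nabla$, and $A$ is the vector valued second fundamental form with trace $H$ and traceless part $\mathring A$. In Euclidean space $\nabla^2X=A$. We write $u_\eta=\ip{\nabla u}{\eta}$ and $s_+=\max(s,0)$, and we fix
\[
m=\frac{n-2}{2},\qquad\alpha=\frac{2n}{n-1},\qquad\beta=(n-2)\alpha .
\]
Then $\alpha+\beta=2n$, $2^\#\beta=4n$, $2^*=2+\frac2m=\frac nm$ and $2^\#=2+\frac1m$.

\subsubsection*{Conformal invariance}

\begin{lemma}\label{Conformal}
Let \eqref{PerpS} hold. After possibly increasing $d$, there are an immersion $\hat X\colon M\to\R^{n+d}$ with
\begin{equation}\label{Half}
\ip{\hat X}{e_1}=0,\qquad\hat\eta=-e_1\qquad\text{on }\del M
\end{equation}
and a smooth $w>0$ such that $g=w^{2/m}\hat g$ and $\Q(f)=\hat\Q_0(wf)$ for all $f$. The map $f\mapsto wf$ preserves $\int_M|f|^{2^*}$ and $\int_{\del M}|f|^{2^\#}$. Moreover $X$ is a cap if and only if $\hat X$ is.
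\end{lemma}

\begin{proof}
We may assume $d\geq2$, by including $\M$ in the space form of one dimension more and extending $S$ perpendicularly. Identify $\M$ conformally with an open subset of $\Sp^{n+d}$. Then $S$ lies in a round hypersphere of dimension greater than $n$, which therefore contains a point outside $X(M)$. Stereographic projection from this point and a rigid motion give $\hat X$.

By \eqref{PerpS}, the boundary has mean curvature $h=(n-1)k$ in $(M,g)$. The Gauss equation says
\[
|H|^2+n^2K=\frac{n}{n-1}\bigl(\mathrm{Scal}_g+|\mathring A|^2\bigr).
\]
Hence
\[
\frac{n-1}{n}\Q(f)=\int_M\Bigl(\frac{4(n-1)}{n-2}|\nabla f|^2+\mathrm{Scal}_gf^2\Bigr)+2\int_{\del M}hf^2+\int_M|\mathring A|^2f^2 .
\]
The first two terms form the conformally covariant Yamabe energy of a manifold with boundary. The last term is covariant as well, since $|\mathring A|^2$ has conformal weight $-2$. This also shows that umbilicity is preserved. The claim about the two integrals follows from the transformation of the volume elements.
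\end{proof}

\subsubsection*{The model balls}
For $\tau\in\R$ and $\la>-\tau_+^2$, the function $\la+|p|^2$ is positive on $\{p\in\R^n\colon p_1\geq\tau\}$. On this half-space the metric
\[
\Bigl(\frac{2}{\la+|p|^2}\Bigr)^2|dp|^2
\]
has curvature $\la$, and the boundary has principal curvatures $\tau$. Adding the point at infinity we obtain a geodesic ball $B(\la,\tau)$, and all geodesic balls in space forms arise in this way. Its volume and boundary area are
\begin{equation}\label{Model}
V_\tau(\la)=\int_{\{p_1>\tau\}}\Bigl(\frac{2}{\la+|p|^2}\Bigr)^ndp,\qquad
L_\tau(\la)=|\Sp^{n-1}|(\la+\tau^2)^{-\frac{n-1}{2}} .
\end{equation}
For $\la>0$ the same integral over all of $\R^n$ equals $|\Sp^n|\la^{-n/2}$.

\begin{defn}
A \emph{profile} is a decreasing homeomorphism $V\colon(\la_*,\infty)\to(0,\infty)$, $\la_*\leq0$, with $V(\la)\leq|\Sp^n|\la^{-n/2}$ for $\la>0$. Its \emph{energy} is the function
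\[
I(v)=n(n-2)\int_0^vV^{-1}(s)\,ds .
\]
\end{defn}

The integral converges because $n\geq3$. So $I$ is continuous on $[0,\infty)$ and $C^1$ on $(0,\infty)$.

\begin{lemma}\label{Energy}
$V_\tau$ is a profile with $\la_*=-\tau_+^2$. Its energy is the function $I_\tau$ from \eqref{Itau}.
\end{lemma}

\begin{proof}
The integral in \eqref{Model} has negative derivative in $\la$ and diverges at $\la=-\tau_+^2$. This gives the first claim. Write $V=V_\tau(\la)$ and $L=L_\tau(\la)$. Scaling gives $nV+2\la\,\del_\la V+\tau\,\del_\tau V=0$. For fixed $\la$ the radius $r$ of the ball satisfies $d\tau/dr=-(\la+\tau^2)$, so that
\[
\del_\tau V=-\frac{L}{\la+\tau^2}=\frac{2}{n-1}\,\del_\la L .
\]
Therefore
\[
\del_\la\bigl(n^2\la V+\alpha\tau L\bigr)=n^2\la\,\del_\la V+n\bigl(nV+\tau\,\del_\tau V\bigr)=n(n-2)\la\,\del_\la V .
\]
Finally, $n^2\la V+\alpha\tau L\to0$ as $\la\to\infty$.
\end{proof}

\section{An estimate on the normal bundle}\label{Normal}

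Define $\gamma_d>0$ by
\begin{equation}\label{gamma}
\gamma_d\int_{\R^d}\bigl(s+|y|^2\bigr)^{-n-\frac d2}dy=\Bigl(\frac2s\Bigr)^n\qquad\forall s>0 .
\end{equation}
For $\la\in\R$ and $\xi\in\R^{n+d}$ put
\[
\rho_\la(\xi)=\gamma_d\bigl(\la+|\xi|^2\bigr)^{-n-\frac d2}
\]
if $\la+|\xi|^2>0$, and $\rho_\la(\xi)=0$ otherwise. In the following lemma $\sigma$ may have either sign, which will allow us to reach the models of negative curvature.

\begin{lemma}\label{Fibre}
Let $\sigma\in\R$, $b\in\R^d$, $c>0$ and $a=\frac{c^2\sigma-|b|^2}{2c}$. Then $\sigma+|y|^2>0$ on $P=\{y\in\R^d\colon a+\ip by>0\}$, and
\begin{equation}\label{Fibre1}
\gamma_d\int_P\frac{(a+\ip by)^n}{(\sigma+|y|^2)^{n+\frac d2}}\,dy\leq c^n .
\end{equation}
\end{lemma}

\begin{proof}
Dividing $a$ and $b$ by $c$, we may assume $c=1$. Then
\begin{equation}\label{Square}
\sigma+|y|^2=2(a+\ip by)+|y-b|^2,
\end{equation}
which proves the first claim. If $b=0$, then either $P$ is empty or \eqref{Fibre1} is \eqref{gamma}.

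Let $b\neq0$. By homogeneity and \eqref{gamma},
\[
\gamma_d\int_{\R^{d-1}}(s+|y'|^2)^{-n-\frac d2}dy'=\gamma_1s^{-n-\frac12}\qquad\forall s>0.
\]
Integration over the directions orthogonal to $b$ thus reduces the claim to $d=1$ and $b>0$. Substitute $a+by=r^2$ with $r>0$, and put $q=a+b^2$. Then $y-b=(r^2-q)/b$. By \eqref{Square} the left hand side of \eqref{Fibre1} becomes
\[
\frac{2\gamma_1}{b}\int_0^\infty\zeta\Bigl(r-\frac qr\Bigr)dr,\qquad\zeta(s)=\Bigl(2+\frac{s^2}{b^2}\Bigr)^{-n-\frac12}.
\]
We claim that
\begin{equation}\label{CS}
\int_0^\infty\zeta\Bigl(r-\frac qr\Bigr)dr\leq\frac12\int_\R\zeta(s)\,ds .
\end{equation}
For $q\leq0$ this holds since $r-q/r\geq r$ and $\zeta$ decreases on $(0,\infty)$. For $q>0$ it is the classical Cauchy--Schl\"omilch identity. Indeed, $\zeta$ is even, so the substitution $r\mapsto q/r$ shows that the integral is unchanged by an extra factor $q/r^2$. The sum of the two integrals is $\int_\R\zeta$.

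By \eqref{CS} and \eqref{gamma}, the left hand side of \eqref{Fibre1} is at most $\gamma_1\int_\R(2+s^2)^{-n-\frac12}ds=1$.
\end{proof}

From now on, until stated otherwise, $M$ is immersed in $\R^{n+d}$.

\begin{defn}
\begin{enumerate}[(i)]
\item A \emph{$\la$-pair} consists of functions $u,c\in C^\infty(M)$ with $c>0$ and
\begin{equation}\label{Pair}
\frac{2c}{n}\Delta u+\frac{|H|^2}{n^2}\leq c^2\bigl(\la+|\nabla u|^2\bigr).
\end{equation}
\item $\Xi(u)$ is the set of all $\xi\in\R^{n+d}$ for which $u-\ip X\xi$ has vanishing gradient and nonnegative Hessian at some point of $M$, possibly on the boundary.
\end{enumerate}
\end{defn}

The set $\Xi(u)$ is closed, since $M$ is compact.

\begin{prop}\label{ABP}
Every $\la$-pair satisfies
\[
\int_{\Xi(u)}\rho_\la\leq\int_Mc^n .
\]
If equality holds, then $M$ is totally umbilic.
\end{prop}

\begin{proof}
As in \cite{Br2}, consider the map $\Phi(x,y)=\nabla u(x)+y$ on the normal bundle of $M$. The function $u-\ip X\xi$ is critical at $x$ precisely if $\xi=\Phi(x,y)$ for some normal vector $y$. Its Hessian there is
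\[
W(x,y)=\nabla^2u-\ip Ay .
\]
Hence $\Xi(u)=\Phi(\{W\geq0\})$. In a normal frame which is parallel at $x$, the differential of $\Phi$ is block triangular with diagonal blocks $W$ and the identity. So its Jacobian is $\det W$.

At a given point $x$ put
\[
\sigma=\la+|\nabla u|^2,\qquad b=-\frac Hn,\qquad a=\frac{c^2\sigma-|b|^2}{2c}.
\]
Then \eqref{Pair} says $\Delta u\leq na$. Where $W\geq0$, the arithmetic-geometric mean inequality gives
\begin{equation}\label{AMGM}
0\leq\det W\leq\Bigl(\frac{\operatorname{tr}W}{n}\Bigr)^n\leq(a+\ip by)_+^n .
\end{equation}
By the area formula, every Borel function $\rho\geq0$ on $\R^{n+d}$ satisfies
\begin{equation}\label{Area}
\begin{split}
\int_{\Xi(u)}\rho&\leq\int_M\int_{\{y\colon W(x,y)\geq0\}}\rho(\nabla u+y)\det W\,dy\\
&\leq\int_M\int_{T_x^\perp M}\rho(\nabla u+y)\,(a+\ip by)_+^n\,dy .
\end{split}
\end{equation}
Take $\rho=\rho_\la$. Since $\la+|\nabla u+y|^2=\sigma+|y|^2$, the last inner integral is at most $c^n$ by Lemma~\ref{Fibre}.

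Suppose equality holds. Then for almost every $x$ this inner integral equals $c^n>0$, so the open set $P$ from Lemma~\ref{Fibre} is nonempty. The density is positive on $P$. Thus for almost every such $x$ and almost every $y\in P$ we have $W\geq0$ and $\det W=(a+\ip by)^n$. By \eqref{AMGM}, $W(x,y)$ is then a multiple of $g$. As $W$ is affine in $y$, it follows that $\mathring A(x)=0$. By continuity $\mathring A$ vanishes everywhere.
\end{proof}

\section{Volume estimates}\label{Volume}

The integral $\int_Mc^n$ is the volume of the metric $c^2g$. We bound it from below by finding a large subset of $\Xi(u)$.

\begin{defn}
Let $\tau\in\R$ and let $V$ be a profile. We say that $M$ satisfies the \emph{$(\tau,V)$-estimate} if
\[
\int_Mc^n\geq V(\la)
\]
for every $\la>\la_*$ and every $\la$-pair with $u_\eta=-\tau$ on $\del M$.
\end{defn}

\begin{rem}\label{Minimum}
Suppose $\xi\notin\Xi(u)$, and let $x$ minimize $u-\ip X\xi$ on $M$. A minimum with vanishing gradient has nonnegative Hessian, even at the boundary. So the gradient does not vanish at $x$, and therefore
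\[
x\in\del M,\qquad u_\eta(x)<\ip{\xi}{\eta(x)} .
\]
\end{rem}

\begin{prop}\label{VolHalf}
If $\eta=-e_1$ on $\del M$, then $M$ satisfies the $(\tau,V_\tau)$-estimate for every $\tau\in\R$. If some pair gives equality, then $M$ is totally umbilic.
\end{prop}

\begin{proof}
By Remark~\ref{Minimum}, $\Xi(u)$ contains $\{\xi_1>\tau\}$. Integrating out the last $d$ coordinates with \eqref{gamma}, we find
\[
\int_{\{\xi_1>\tau\}}\rho_\la=V_\tau(\la).
\]
Both claims now follow from Proposition~\ref{ABP}.
\end{proof}

The next two estimates are needed only for Theorem~\ref{Other}.

\begin{prop}\label{VolConvex}
In the situation of Theorem~\ref{Other}(i), $M$ satisfies the $(0,V)$-estimate with $V(\la)=\theta|\Sp^n|\la^{-n/2}$, $\la>0$.
\end{prop}

\begin{proof}
The measure $\mu=\rho_\la\,d\xi$ is invariant under the orthogonal group and has total mass $|\Sp^n|\la^{-n/2}$. By Proposition~\ref{ABP} it suffices to show that $\Xi(u)$ carries at least the fraction $\theta$ of this mass whenever $u_\eta=0$.

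Let $\eta$ be the outward normal. The open cone lies in the recession cone of $\Omega$, so each of its vectors satisfies $\ip\xi\eta\leq0$ on $\del M$. By Remark~\ref{Minimum} the cone is contained in $\Xi(u)$.

Now let $\eta=\nu\circ X$, where $\nu$ is the inward normal of $\Omega$. Choose a dense sequence $(x_i)$ in $\del M$ and define the convex functions
\[
\psi(\xi)=\max_{\del M}\bigl(\ip X\xi-u\bigr),\qquad\psi_j(\xi)=\max_{i\leq j}\bigl(\ip{X(x_i)}{\xi}-u(x_i)\bigr).
\]
Then $\psi_j\to\psi$, and hence $D\psi_j\to D\psi$ almost everywhere. Where $\psi$ is differentiable, every maximizer $x$ has $X(x)=D\psi(\xi)$. By Remark~\ref{Minimum} the complement of $\Xi(u)$ is, up to a null set, contained in
\[
Z=\{\xi\colon\ip{\xi}{\nu(D\psi(\xi))}>0\}.
\]

Fix $j$. For $z\in\{X(x_1),\dots,X(x_j)\}$ let $E_z$ be the set of those $\xi$ for which $\psi_j(\xi)$ is attained at some $x_i$ with $X(x_i)=z$. These polyhedra cover $\R^{n+d}$ and overlap only in null sets. Convexity gives $\ip{z'-z}{\nu(z)}\geq0$ for all $z'\in\del\Omega$, and so
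\[
E_z-t\nu(z)\subset E_z\qquad\forall t\geq0 .
\]
The reflection in $\nu(z)^\perp$ therefore maps $E_z\cap\{\ip{\xi}{\nu(z)}>0\}$ into $E_z\cap\{\ip{\xi}{\nu(z)}<0\}$. Summing over $z$, we see that $\{\ip{\xi}{\nu(D\psi_j(\xi))}>0\}$ carries at most half the mass of $\mu$. By the continuity of $\nu$ and Fatou's lemma, so does $Z$.
\end{proof}

\begin{prop}\label{VolBall}
Let $d\leq2$ and $R>0$. Then $M$ satisfies the $(-R,V^R)$-estimate with the profile
\[
V^R(\la)=\int_{\{p\in\R^n\colon|p|<R\}}\Bigl(\frac{2}{\la+|p|^2}\Bigr)^ndp,\qquad\la>0 .
\]
\end{prop}

\begin{proof}
We may assume $d=2$. By Remark~\ref{Minimum}, $\Xi(u)$ contains the ball $\{|\xi|<R\}$. Consider any orthogonal splitting $\xi=p+y\in\R^n\oplus\R^2$. If $|p|<R$, polar coordinates and \eqref{gamma} give
\[
\int_{\{y\colon|p+y|\geq R\}}\rho_\la(p+y)\,dy=\Bigl(\frac{2}{\la+R^2}\Bigr)^n=:\ell ,
\]
independently of $p$. We move this mass into a thin shell inside the ball. For $0<r<R$ let
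\[
\rho=\rho_\la\mathbf 1_{\{|\xi|<R\}}+\frac{\ell}{\pi(R^2-r^2)}\mathbf 1_{\{r<|\xi|<R\}} .
\]
On each fibre $p+\R^2$ the second summand has mass at most $\ell$, with equality if $|p|<r$. Hence
\[
\int_{\Xi(u)}\rho\geq V^r(\la).
\]

The function $y\mapsto(a+\ip by)_+^n$ is convex, so its mean over the circle $|y|=t$ is nondecreasing in $t$. On each fibre, $\rho$ arises from $\rho_\la$ by discarding mass or moving it to smaller circles. Thus the last inner integral in \eqref{Area} is no larger for $\rho$ than for $\rho_\la$, and is at most $c^n$. We obtain $V^r(\la)\leq\int_Mc^n$ and let $r\to R$.
\end{proof}

\section{Sobolev inequalities}\label{SobolevSec}

We first show that subsolutions of a Yamabe type problem give rise to pairs. The nonlinearity is allowed to grow more slowly than the critical power.

\begin{lemma}\label{Transform}
Let $\varphi\colon(0,\infty)\to(0,\infty)$ be smooth with $s\varphi'(s)\leq\varphi(s)/m$. Suppose that $0<f\in C^\infty(M)$ and $c=\varphi(f)$ satisfy
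\begin{equation}\label{Yamabe}
\begin{aligned}
-\frac{2n}{m}\Delta f+|H|^2f&\leq n^2\la c^2f&&\text{in }M,\\
f_\eta&=m\tau cf&&\text{on }\del M .
\end{aligned}
\end{equation}
Then there is a $\la$-pair $(u,c)$ with $u_\eta=-\tau$.
\end{lemma}

\begin{proof}
Let $u=U(f)$, where $U'(s)=-1/(ms\varphi(s))$. Then $u_\eta=-\tau$. Since $m+1=\frac n2$,
\[
U''=\frac{1+s\varphi'/\varphi}{ms^2\varphi}\leq\frac{m+1}{m^2s^2\varphi}=\frac n2\,\varphi\,(U')^2 .
\]
Using $U'<0$ and \eqref{Yamabe}, we get
\[
\Delta u=U'\Delta f+U''|\nabla f|^2\leq\frac{n^2\la c^2-|H|^2}{2nc}+\frac n2\,c\,|\nabla u|^2 .
\]
This is \eqref{Pair}.
\end{proof}

\begin{prop}\label{Abstract}
Suppose that $M$ satisfies the $(\tau,V)$-estimate, and let $I$ be the energy of $V$. Then
\begin{equation}\label{Abstract1}
\Q_0(f)-\beta\tau\int_{\del M}|f|^{2^\#}\geq I\Bigl(\int_M|f|^{2^*}\Bigr)\qquad\forall f\in H^1(M).
\end{equation}
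\end{prop}

\begin{proof}
(i) \emph{Truncation.} For $\delta>0$ define
\[
\varphi(s)=\Bigl(\frac{s}{1+\delta s}\Bigr)^{\frac1m},\qquad s\geq0,
\]
and
\[
F(s)=2^*\int_0^{|s|}\varphi(t)^2\,t\,dt,\qquad G(s)=2^\#\int_0^{|s|}\varphi(t)\,t\,dt .
\]
The function $\varphi$ is bounded and $0\leq s\varphi'\leq\varphi/m$. Hence $F$ and $G$ are $C^1$ with derivatives of linear growth, and $s^2\leq C_\delta(1+F(s))$. As $\delta\downarrow0$ they increase to $|s|^{2^*}$ and $|s|^{2^\#}$ respectively. From $\varphi^{n-2}\leq s^2$ we obtain
\[
(\varphi^n)'\leq2^*\frac{\varphi^n}{s}\leq2^*\varphi^2s=F',
\]
and therefore
\begin{equation}\label{phiF}
\varphi^n\leq F\qquad\text{on }[0,\infty).
\end{equation}

Fix $\epsilon>0$ and $v_1>0$. Write $v(f)=\int_MF(f)$ and consider
\[
\mathcal J(f)=\Q_0(f)-\beta\tau\int_{\del M}G(f)-I(v(f))+\epsilon\,v(f)
\]
on $\mathcal A=\{f\in H^1(M)\colon v(f)\leq v_1\}$. It suffices to prove $\mathcal J\geq0$ on $\mathcal A$. Indeed, for a given $f$ we can then choose $v_1>\int_M|f|^{2^*}$ and let $\epsilon,\delta\to0$.

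(ii) \emph{A minimizer.} Suppose $\inf_{\mathcal A}\mathcal J<0$. The set $\mathcal A$ is bounded in $L^2(M)$. Moreover $G(s)\leq C_\delta s^2$, and for every $\kappa>0$
\[
\int_{\del M}f^2\leq\kappa\int_M|\nabla f|^2+C_\kappa\int_Mf^2 .
\]
So $\mathcal J$ is bounded below on $\mathcal A$, and minimizing sequences are bounded in $H^1(M)$. The maps from $H^1(M)$ to $L^2(M)$ and to $L^2(\del M)$ are compact. Hence there is a minimizer $f$, and we may take $f\geq0$. Since $\mathcal J(0)=0$, we have $v:=v(f)>0$.

The constraint is regular, because $\int_MF'(f)f>0$. Thus there is a multiplier $\mu\geq0$ such that $f$ is a critical point of $\mathcal J+\mu\,v(\cdot)$. Define $\la_0$ by
\[
n(n-2)\la_0=I'(v)-\epsilon-\mu ,
\]
so that $\la_0<V^{-1}(v)$. Using $2^*n(n-2)=2n^2$ and $2^\#\beta=4n$, we find that $f$ is a weak solution of
\begin{equation}\label{EL}
\begin{aligned}
-\frac{2n}{m}\Delta f+|H|^2f&=n^2\la_0\varphi(f)^2f&&\text{in }M,\\
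f_\eta&=m\tau\varphi(f)f&&\text{on }\del M .
\end{aligned}
\end{equation}
This can be read as a linear Robin problem with bounded coefficients. By standard regularity theory $f$ is H\"older continuous, and then $C^1$ up to the boundary and $C^2$ inside. The strong maximum principle and the Hopf lemma give $f>0$ on $M$. Consequently $f\in C^\infty(M)$.

(iii) \emph{The contradiction.} Choose $\la$ with $\max(\la_0,\la_*)<\la<V^{-1}(v)$. Then \eqref{Yamabe} holds for $c=\varphi(f)$. Lemma~\ref{Transform}, the $(\tau,V)$-estimate and \eqref{phiF} yield
\[
v<V(\la)\leq\int_M\varphi(f)^n\leq\int_MF(f)=v ,
\]
which is impossible.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Sobolev}]
By Lemma~\ref{Conformal} we may assume that $M$ is immersed in $\R^{n+d}$ with \eqref{Half}. Now combine Proposition~\ref{VolHalf}, Proposition~\ref{Abstract} and Lemma~\ref{Energy}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Other}]
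The profile in Proposition~\ref{VolConvex} has energy $n^2(\theta|\Sp^n|)^{2/n}v^{(n-2)/n}$, so (i) follows from Proposition~\ref{Abstract}.

In the same way, Proposition~\ref{VolBall} gives (ii) with the energy $I^R$ of $V^R$ in place of $J_R$. It remains to show that $I^R(v)$ is attained on a flat disk. By scaling we may take its radius to be $R$. The functions
\[
f_\la(x)=\Bigl(\frac{2}{\la+|x|^2}\Bigr)^m,\qquad\la>0,
\]
satisfy $\int f_\la^{2^*}=V^R(\la)$. They solve \eqref{EL} with $\varphi(s)=s^{1/m}$, $\la_0=\la$ and $\tau=-R$. So each $f_\la$ is a critical point of the difference of the two sides of \eqref{Abstract1}, and this difference is constant along the family. It tends to $0$ as $\la\to\infty$. Hence $J_R=I^R$.
\end{proof}

\section{Minimality of the caps}\label{Caps}

\begin{lemma}\label{Umbilic}
A totally umbilic immersion $X\colon M\to\R^{n+d}$ with \eqref{Half} is an embedding onto a hemisphere.
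\end{lemma}

\begin{proof}
Since $M$ is connected, $X$ is a local diffeomorphism into an $n$-plane or a round $n$-sphere $\Sigma$, and $e_1$ is tangent to $\Sigma$ along $X(\del M)$. The height $\ip{X}{e_1}$ increases in the inward direction, so it has an interior maximum. This excludes the plane. Thus $\Sigma$ is a sphere with center on $\{x_1=0\}$, and each component of $\del M$ covers the equator $\Sigma\cap\{x_1=0\}$. As $n\geq3$, these coverings are diffeomorphisms.

Attach a copy of $\Sigma\cap\{x_1\leq0\}$ to each boundary component. Because $\eta=-e_1$, we obtain a local homeomorphism from a closed connected manifold to $\Sigma$. It is a covering, hence a homeomorphism. So $X$ embeds $M$ onto $\Sigma\cap\{x_1\geq0\}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{SpaceForms}]
Since $2n-\beta=\alpha$, the inequality is \eqref{Sobolev1} with $f=1$ and $\tau=k$.

On a cap $|H|$ is constant. The cap is a geodesic ball in a space form of curvature $\la=K+|H|^2/n^2$, and its boundary has principal curvatures $k$. So it is isometric to $B(\la,k)$, and equality holds by \eqref{Itau}.

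Conversely, suppose that equality holds. Pass to the immersion $\hat X$ and the function $w$ of Lemma~\ref{Conformal}. Then $w$ is smooth and positive and gives equality in \eqref{Abstract1} for $\tau=k$ and $I=I_k$. It therefore minimizes the difference of the two sides. Its Euler--Lagrange equation is \eqref{EL} with
\[
\varphi(s)=s^{\frac1m},\qquad\la_0=V_k^{-1}(v),\qquad v=\int_Mw^{2^*},
\]
where the integral is taken with respect to $\hat g$. Lemma~\ref{Transform} gives a $\la_0$-pair with $u_\eta=-k$ and
\[
\int_Mc^n=v=V_k(\la_0).
\]
By Proposition~\ref{VolHalf}, $\hat X$ is totally umbilic. By Lemma~\ref{Umbilic} it is a cap, and hence so is $X$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Main}]
Part (i) is Theorem~\ref{SpaceForms} with $K=0$ and $k=1$.

For (ii) put $s=(\omega_n/|M|)^{1/n}$ and apply \eqref{Sobolev1} with $\tau=1$ to the constant $f=s^m$. Then $\int_Mf^{2^*}=\omega_n$. The corresponding model ball is the flat unit disk, so $I_1(\omega_n)=\alpha|\Sp^{n-1}|$. We obtain
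\[
s^{n-2}\int_M|H|^2+\alpha\bigl((n-1)s^{n-2}-(n-2)s^{n-1}\bigr)|\del M|\geq\alpha|\Sp^{n-1}| .
\]
On $(0,\infty)$ the polynomial in parentheses has maximum $1$, attained only at $s=1$. Hence
\[
s^{n-2}\int_M|H|^2+\alpha|\del M|\geq\alpha|\Sp^{n-1}| ,
\]
which is \eqref{Main2}. Equality forces $|M|=\omega_n$ and equality in \eqref{Main1}. Then $M$ is a cap of area $\omega_n$, i.e. a flat unit disk. Such a disk does give equality.

Finally, let $C_r$ be a cap cut from a sphere of radius $r$. As $r\to\infty$ we have $|C_r|\to\omega_n$, and by \eqref{Model}
\begin{align*}
\int_{C_r}|H|^2&=n^2\omega_nr^{-2}+o(r^{-2}),\\
|\Sp^{n-1}|-|\del C_r|&=\frac{n(n-1)}{2}\,\omega_nr^{-2}+o(r^{-2}).
\end{align*}
Thus \eqref{Main2} fails for large $r$ if $\frac{n-1}{2n}$ is replaced by any smaller number.
\end{proof}

\end{document}
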